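\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bT{\mathbb{T}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}

\begin{document}

\title[It\^o equations having no strong solutions]
{On nondegenerate It\^o equations having no strong solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\geq2$ a weakly well-posed, time homogeneous, uniformly nondegenerate It\^o equation may have no strong solution for any starting point. This happens with unit diffusion and a divergence free drift lying in all subcritical Morrey classes with exponent $p<2$. It happens without drift for every modulus of continuity of the diffusion matrix that violates the Watanabe--Yamada condition, in particular in every H\"older class of order less than one. It also happens for a scalar diffusion coefficient taking one value in a ball and another value outside.
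\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout the article $d\geq2$. Given on $\bR^d$ a bounded Borel $d\times d$ matrix $\sigma$ and a Borel vector field $b$, we consider the equation
\begin{equation}\label{sde}
x_t=x+\int_0^t\sigma(x_s)\,dw_s+\int_0^tb(x_s)\,ds.
\end{equation}
A \emph{solution} is a continuous adapted process on a filtered probability space, carrying a Wiener process $w_t$ relative to the filtration, such that $\int_0^t|b(x_s)|\,ds<\infty$ and \eqref{sde} holds. The equation is \emph{weakly well posed} if, for each $x$, solutions exist and all have the same law. A solution on $[0,T]$ is \emph{strong} if it is adapted to the completed filtration of $w$. By a \emph{pair} we mean two solutions $x_t,y_t$, possibly with different starting points, on one filtered space and with the same $w$. We say that \eqref{sde} \emph{branches at $x$} if there is a pair starting from $(x,x)$ such that
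$$
\inf\{t:x_t\ne y_t\}=0\quad\text{(a.s.)}.
$$

For $\delta\in(0,1)$, the symmetric matrices with spectrum in $[\delta,\delta^{-1}]$ form the set $\bS_\delta$. For $p\geq1$ and $\beta>0$ we use the Morrey norms
$$
\|b\|_{p,\beta}=\sup_{\rho\leq1}\sup_{x}\rho^{\beta}
\Big(\fint_{B_\rho(x)}|b|^p\,dy\Big)^{1/p}.
$$
The value $\beta=1$ is critical for the scaling of \eqref{sde}, and smaller values are subcritical.

Krylov \cite{Kr21} showed that the Aleksandrov estimates survive the addition of a drift whose critical Morrey norm, with a certain exponent $d_0\in(d/2,d)$, is locally small. He suggested applying them to the theory of weak and strong solutions started in \cite{BFGM}, \cite{RZ1}, \cite{RZ2}. By now the weak theory reaches all exponents $p>1$, whereas the strong theory stops at square summable drifts. There is a similar and much older gap for $\sigma$: continuity and nondegeneracy give weak well-posedness, but the general theorems on strong solutions for $d\geq 2$ require about one derivative. Our purpose is to show that neither gap can be closed.

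\begin{theorem}\label{thm1}
Let $\sigma$ be the unit matrix. There is a periodic divergence free vector field $b$ on $\bR^d$ with
\begin{equation}\label{morrey}
\|b\|_{p,\beta}<\infty\quad\text{for all}\quad p\in[1,2),\ \beta>0,
\end{equation}
such that \eqref{sde} is weakly well posed, branches at every point, and has no strong solution on $[0,T]$ for any $x\in\bR^d$ and $T>0$.
\end{theorem}

\begin{remark}
By \eqref{morrey} with $\beta=1/2$, the critical Morrey norm of $b$ over balls of radius at most $R_0$ tends to zero with $R_0$. For $d=2$ we have $d_0<2$, so this drift satisfies Assumption 1.2 of \cite{Kr21} with $p_0=d_0$, $q_0=\infty$. For every $d$ it belongs to the Kato class:
$$
\lim_{\rho\downarrow0}\sup_x\int_{B_\rho(x)}|b(y)|\,|x-y|^{1-d}\,dy=0.
$$
The field is an explicit sum of four shear flows, and its stream function is H\"older continuous of every order less than one.
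\end{remark}

The second result identifies the moduli of continuity of a nondegenerate $\sigma$ that guarantee strong solvability.

\begin{theorem}\label{thm2}
Let $b=0$ and $\delta\in(0,1)$. Let $\omega$ be a continuous concave nondecreasing function on $[0,\infty)$ vanishing only at zero, and consider the conditions
\begin{equation}\label{mod}
|\sigma(x)-\sigma(y)|\leq\omega(|x-y|),\quad x,y\in\bR^d,
\end{equation}
\begin{equation}\label{WY}
\int_0^1\frac{r\,dr}{\omega^2(r)}=\infty.
\end{equation}

(i) If \eqref{WY} holds, then for every bounded $\sigma$ satisfying \eqref{mod} and every $x$ equation \eqref{sde} has a pathwise unique strong solution.

(ii) If \eqref{WY} fails, then there is a periodic $\bS_\delta$-valued $\sigma$ satisfying \eqref{mod} such that \eqref{sde} is weakly well posed, branches at every point, and has no strong solution on $[0,T]$ for any $x\in\bR^d$ and $T>0$.
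\end{theorem}

Assertion (i) is essentially due to Watanabe and Yamada \cite{WY}; the new part is (ii). It applies to $\omega(r)=r^\alpha$ for every $\alpha\in(0,1)$, and to moduli behaving like $r|\ln r|^{\gamma}$ near zero exactly when $\gamma>1/2$. Thus, on the scale of moduli of continuity, nondegeneracy gives no help at all for $d\geq2$, even if $\sigma$ is arbitrarily close to the unit matrix.

In the third result the coefficient is piecewise constant.

\begin{theorem}\label{thm3}
Let $\cO\subset\bR^d$ be a domain of class $C^3$ having a boundary point at which the second fundamental form is definite. Let $b=0$, let $\sigma_-\ne\sigma_+$ be positive numbers, and let $\sigma$ be the scalar equal to $\sigma_-$ in $\cO$ and to $\sigma_+$ elsewhere. Then \eqref{sde} is weakly well posed and has no strong solution on $[0,T]$ for any $x\in\bR^d$ and $T>0$.
\end{theorem}

Every bounded $C^3$ domain qualifies: take a boundary point farthest from the origin. For instance, the equation
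$$
dx_t=(1+I_{|x_t|<1})\,dw_t
$$
has no strong solution in the plane. Curvature is essential here. If $\cO$ is a half-space, the normal coordinate satisfies a one-dimensional equation covered by Nakao's theorem \cite{Na}, and all solutions are strong.

Let us compare these statements with what is known. For unit $\sigma$, strong solutions were constructed by Zvonkin \cite{Zv} and Veretennikov \cite{Ve} for bounded $b$, by Krylov and R\"ockner \cite{KR} in subcritical Lebesgue classes, and by R\"ockner and Zhao \cite{RZ2} in critical ones. For drifts with small critical Morrey norm and $p>2$, and for form-bounded drifts, see Krylov \cite{Kr23}, \cite{Kr26} and Kinzebulatov and Madou \cite{KM}. Weak existence and uniqueness need less: see Bass and Chen \cite{BC} for the Kato class and Kinzebulatov \cite{Ki} for Morrey classes with any $p>1$. As far as we know, it has been open whether the solutions are strong for time independent drifts in these larger classes. Theorem \ref{thm1} gives a negative answer and shows that the threshold for the Morrey exponent is $2$ in every dimension. We make no claim about $p=2$ itself.

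The earlier negative results with unit $\sigma$ and a unique law that we know of use drifts of other kinds. Tsirelson's drift \cite{Ts} depends on the past of the path. The closest work is that of Hess-Childs and Rowan \cite{HR}, who construct, for each $\alpha<0$, a time dependent drift in $L^\infty_tC^\alpha_x$ with weak but not pathwise uniqueness. Luo and Zhao \cite{LZ} have a divergence free example in $L^\infty_tL^d_x$, without smallness, which concentrates near the starting point as $t\downarrow0$. Our drift is independent of time, is a function, belongs to $C^\alpha$ for all $\alpha<0$ at once, and serves all starting points.

Concerning $\sigma$, in dimension one H\"older continuity of order $1/2$ suffices by Yamada and Watanabe \cite{YW}. So does bounded variation together with a positive lower bound, by Nakao \cite{Na}. Barlow \cite{Ba} gave nondegenerate one-dimensional counterexamples of every H\"older order below $1/2$. The multidimensional examples in \cite{WY} have $\sigma$ vanishing at the starting point; they possess a constant, hence strong, solution and lack uniqueness in law. We are not aware of earlier nondegenerate examples of H\"older order greater than $1/2$. Theorems \ref{thm2} and \ref{thm3} show that neither of the two one-dimensional criteria extends to $d\geq2$.

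Several ideas below are borrowed. The use of coefficients that are rough at all places and scales goes back to \cite{Ba}, and separation of two solutions through a sequence of scales is the mechanism of \cite{HR}. The effect of incompressibility on the two-point motion is familiar from the theory of stochastic flows with infinite-dimensional noise, see Le Jan and Raimond \cite{LR}. Here the noise is finite-dimensional, and a similar two-point motion appears after averaging over the position of one of the particles. The drift is removed by Zvonkin's transformation \cite{Zv}. The observation that, for scalar $\sigma$, the difference of two solutions is a time-changed Wiener process underlies the examples in \cite{WY}.

In Section \ref{aux} we prove a criterion for branching and construct matrix fields to which it applies. Sections \ref{s1}, \ref{s2}, and \ref{s3} contain the proofs of the three theorems. The change of variables used in Section \ref{s1} is justified in Section \ref{app}.

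A few words on notation. The ball of radius $\rho$ centered at $x$ is $B_\rho(x)$, $B_\rho=B_\rho(0)$, and $\fint$ stands for the average. For a matrix $S$ we denote by $S^*$ its transpose and by $|S|$ its Hilbert--Schmidt norm; $I$ is the unit matrix. For a vector field $u$ we set $(Du)^{ij}=D_ju^i$. We write $\delta_zF=F(\cdot+z)-F$, and for a pair we always put $z_t=y_t-x_t$. The letters $N$ and $c$ denote positive constants that may change from line to line.

\section{Auxiliary results}\label{aux}

In this section $b=0$ and the matrices $\sigma,\sigma^{-1}$ are bounded. The first lemma collects standard facts.

\begin{lemma}\label{pairs}
Let \eqref{sde} be weakly well posed and let $\sigma$ be continuous outside a closed set of measure zero.

(i) For any $x,y$ there is a pair starting from $(x,y)$.

(ii) Take pairs starting from $(x,y_n)$, where $y_n\to x$. Then the laws of $(x_\cdot,y_\cdot,w_\cdot)$ are relatively compact, and each limit point is the law of a pair starting from $(x,x)$.

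(iii) Suppose that there is a strong solution on $[0,T]$ starting from $x$. Then the members of any pair starting from $(x,x)$ coincide on $[0,T]$, and for the pairs in (ii) we have $\sup_{t\leq T}|z_t|\to0$ in probability.
\end{lemma}

\begin{proof}
For (i), take two solutions that are conditionally independent given $w$. This is the Yamada--Watanabe construction, see \cite[\S5.3.D]{KS}.

In (ii) tightness follows from the boundedness of $\sigma$. Any limit is a martingale in its own filtration, and its last component is a Wiener process. The Aleksandrov--Krylov estimate $E\int_0^Tf(x_t)\,dt\leq N\|f\|_{L_d}$ (see \cite[Ch.~2]{Kr77}) holds uniformly in $n$ and passes to the limit. Hence the limit spends zero time in the set of discontinuity of $\sigma$. So $\int_0^t\sigma(x_s)\,ds$ and $\int_0^t\sigma\sigma^*(x_s)\,ds$ are almost surely continuous functionals of the path, and in the limit they are still the brackets of $x$ with $w$ and with itself. Thus $x_t-\int_0^t\sigma(x_s)\,dw_s$ has zero bracket. The same applies to $y_t$.

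In (iii), since $w_t=\int_0^t\sigma^{-1}(x_s)\,dx_s$, the joint law of $(x_\cdot,w_\cdot)$ is unique (cf.\ \cite{Ch}). If $x_\cdot=F(w_\cdot)$ on $[0,T]$ for one solution and a Borel $F$, the same is true for every solution. This gives the first claim, and the second follows from (ii).
\end{proof}

Define $\theta>1$ by $\theta^2=1+10^{-8}$. Let $0=n_0<n_1<\dots$ be integers such that
\begin{equation}\label{nk}
n_k-n_{k-1}\geq\theta^k,\qquad\sum_kn_k\theta^{-2k}<\infty,
\end{equation}
and set
$$
r_k=2^{-n_k},\qquad s_k=2^{-k^3},\qquad\Lambda_k=4^{k^2}.
$$
We shall constantly use that, for every $m>0$,
\begin{equation}\label{scales}
\Lambda_k^ms_k\to0,\qquad s_k^{-m}r_k/r_{k-1}\to0\qquad(k\to\infty).
\end{equation}
For $z\neq0$ introduce the following quadratic form on matrices:
$$
Q_z(S)=|S|^2-\frac52\,\frac{|S^*z|^2}{|z|^2}.
$$

\begin{theorem}\label{crit}
Let $d=2$ and $|\sigma-I|\leq1/2$. Suppose that for all large $k$
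\begin{equation}\label{H1}
|\sigma(x)-\sigma(y)|\leq\Lambda_k(|x-y|+r_{k+2}),\quad x,y\in\bR^2,
\end{equation}
and, whenever $r_{k+1}\leq|z|\leq r_k$ and $B$ is a disc of radius $s_k$,
\begin{equation}\label{H2}
\fint_BQ_z(\delta_z\sigma)\,dx\geq\theta^{2k}|z|^2.
\end{equation}
Then $\sigma$ is H\"older continuous of every order less than one, and \eqref{sde} is weakly well posed and branches at every point.
\end{theorem}

\begin{proof}
If $r_{k+1}\leq|x-y|\leq r_k$ and $\alpha\in(0,1)$, the right-hand side of \eqref{H1} is at most $2\Lambda_kr_k^{1-\alpha}|x-y|^\alpha$. This gives the H\"older continuity, and weak well-posedness follows from \cite{SV}. We also need the classical parametrix estimate for nondegenerate coefficients of H\"older order $1/2$ (see \cite[Ch.~1]{Fr}). It says that $x_t$ has a density $p(t,x,\cdot)$ and, for $t\leq1$,
\begin{equation}\label{param}
|p(t,x,y)-p_0(t,x,y)|\leq Nt^{1/4}\,t^{-1}e^{-|x-y|^2/(Nt)},
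\end{equation}
where $p_0(t,x,\cdot)$ is the density of $x+\sigma(x)w_t$.

\emph{Step 1.} Take a pair starting from $(x,x+z)$ with $r:=|z|\in[r_{k+1},r_k]$. Write $s=s_k$, $\Lambda=\Lambda_k$, and set
\begin{equation}\label{gamma}
\gamma=s\wedge\inf\{t:|z_t-z|\geq rs^{1/4}\}.
\end{equation}
We claim that for all large $k$, uniformly with respect to the pair,
\begin{equation}\label{step}
E(r/|z_\gamma|)^{1/2}\leq1-\theta^{2k}s_k/5.
\end{equation}

We have $dz_t=S_t\,dw_t$ with $S_t=\sigma(y_t)-\sigma(x_t)$. By \eqref{H1} and \eqref{scales}, for $t\leq\gamma$,
\begin{equation}\label{freeze}
|S_t|\leq3\Lambda r,\qquad|S_t-\delta_z\sigma(x_t)|\leq2\Lambda rs^{1/4}.
\end{equation}
In particular, $P(\gamma<s)\leq r^{-2}s^{-1/2}E|z_\gamma-z|^2\leq9\Lambda^2s^{1/2}$. By It\^o's formula,
$$
E(r/|z_\gamma|)^{1/2}=1-\frac14E\int_0^\gamma r^{1/2}|z_t|^{-5/2}Q_{z_t}(S_t)\,dt.
$$
Put $q=r^{-2}Q_z(\delta_z\sigma)$, so that $|q|\leq N\Lambda^2$. By \eqref{gamma} and \eqref{freeze} the integrand differs from $q(x_t)$ by at most $N\Lambda^2s^{1/4}$. Therefore
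$$
E(r/|z_\gamma|)^{1/2}\leq1-\frac14\int_0^sEq(x_t)\,dt+N\Lambda^4s^{5/4}.
$$
By \eqref{param}, the $L_1$ distance between $p(t,x,\cdot)$ and $p_0(t,x,\cdot)$ is at most $Nt^{1/4}$. Convolution with the uniform density on $B_s$ changes $p_0(t,x,\cdot)$ by at most $Nst^{-1/2}$ in $L_1$. After that convolution \eqref{H2} is applicable, and we obtain
$$
Eq(x_t)\geq\theta^{2k}-N\Lambda^2(t^{1/4}+st^{-1/2}).
$$
Since $\Lambda^4s^{1/4}\to0$, this yields \eqref{step}.

\emph{Step 2.} Fix a large $K$ and take a pair with $0<|z_0|\leq r_K$. Set $\gamma_0=0$. As long as $|z_{\gamma_i}|\leq r_K$, define $k_i$ by $r_{k_i+1}<|z_{\gamma_i}|\leq r_{k_i}$ and obtain $\gamma_{i+1}-\gamma_i$ by applying \eqref{gamma} to the pair restarted at $\gamma_i$. Let $\nu\leq\infty$ be the first $i$ with $|z_{\gamma_i}|>r_K$, and put $\gamma_i=\gamma_\nu$ for $i>\nu$. Note that $0<|z_{\gamma_i}|\leq2r_K$ for all $i$.

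Estimate \eqref{step} holds conditionally on the past at time $\gamma_i$. Hence $|z_{\gamma_i}|^{-1/2}$ is a positive supermartingale, and the sequence $k_i$ is almost surely bounded. Next, let $Y_i=\ln|z_{\gamma_i}|$. From $a\geq2(1-e^{-a/2})$ and \eqref{step} we get, on $\{i<\nu\}$,
$$
E(Y_{i+1}-Y_i\mid\cF_{\gamma_i})\geq\theta^{2k_i}s_{k_i}/3.
$$
Define $v=\theta^{-2k}$ on $(\ln r_{k+1},\ln r_k]$ and $V(a)=\int_{-\infty}^av(a')\,da'$ for $a\leq0$. The function $V$ is finite by \eqref{nk} and convex since $v$ is nondecreasing. Consequently, on $\{i<\nu\}$,
$$
E(V(Y_{i+1})-V(Y_i)\mid\cF_{\gamma_i})\geq v(Y_i)\theta^{2k_i}s_{k_i}/3=s_{k_i}/3,
$$
and so
$$
E\sum_{i<\nu}s_{k_i}\leq3V(\ln(2r_K))=:\varepsilon_K,\qquad\lim_{K\to\infty}\varepsilon_K=0.
$$
As the $k_i$ are bounded, $\nu<\infty$ (a.s.), and $E\gamma_\nu\leq\varepsilon_K$. Thus for each $T>0$
\begin{equation}\label{escape}
P\big(\sup_{t\leq T}|z_t|\geq r_K\big)\geq1-\varepsilon_K/T.
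\end{equation}
The event here is a closed set of paths. Letting $z_0\to0$ and using Lemma \ref{pairs}, we find a pair starting from $(x,x)$ for which \eqref{escape} holds for all large $K$ and all $T$. Letting $K\to\infty$ and then $T\downarrow0$, we see that the equation branches at $x$.
\end{proof}

\begin{remark}\label{dim}
Let $\sigma$ be as in Theorem \ref{crit}. For any $d\geq2$ consider the block diagonal matrix formed by $\sigma(x^1,x^2)$ and the unit matrix of size $d-2$. It is H\"older continuous and nondegenerate, so the corresponding equation is weakly well posed. Adding independent Wiener coordinates to planar pairs shows that it branches at every point. By Lemma \ref{pairs}\,(iii) it has no strong solutions.
\end{remark}

Now we construct planar matrix fields for which \eqref{H1} and \eqref{H2} hold. Let either $\mu_k=1$ for all $k$, or $\mu_k=2^{k^2}$ for all $k$. Put $\chi=I_{[0,1/2)}-I_{[1/2,1)}$ and let $f_k$ be the $r_k$-periodic function on $\bR$ such that
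$$
f_k(a)=\theta^k\mu_k\,\chi(\mu_k^2a/r_k),\quad a\in[0,r_k).
$$
Its primitive $g_k(a)=\int_0^af_k(a')\,da'$ is also $r_k$-periodic, and
\begin{equation}\label{fk}
\|f_k\|_{L_p(0,1)}=\theta^k\mu_k^{1-2/p}\quad(1\leq p\leq\infty),\qquad0\leq g_k\leq\theta^kr_k.
\end{equation}
Take $k_0\geq1$ so large that $\theta^{k}\geq2k^2+1$ for $k\geq k_0$. For such $k$ the function $f_k$ is constant on each interval $[ir_{k+1},(i+1)r_{k+1})$, $i\in\mathbb Z$. Hence the $f_k$, $k\geq k_0$, are orthogonal in $L_2(0,1)$.

Let $\xi$ run through the four vectors $(1,0)$, $(0,1)$, $(1,1)$, $(1,-1)$. For each of them take a unit vector $\eta_\xi\perp\xi$ and an arbitrary unit vector $\nu_\xi$, and define
\begin{equation}\label{G}
g=\sum_{k\geq k_0}g_k,\qquad G(x)=\sum_\xi g(\xi\cdot x)\,\eta_\xi\nu_\xi^*.
\end{equation}
Note that $\sup|G|\to0$ as $k_0\to\infty$. By a \emph{$k$-ellipse} we mean a solid ellipse $\cE$ with semiaxes in $[s_k/2,2s_k]$. We write $\|F\|_\cE^2=\fint_\cE|F|^2\,dx$.

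\begin{lemma}\label{field}
For all large $k$ the function $G$ satisfies \eqref{H1}, and the following holds. If $\cE$ is a $k$-ellipse, $r_{k+1}/2\leq|z|\leq2r_k$, $|z'-z|\leq|z|/400$, and $S$ is a matrix-valued function with $\|S-\delta_zG\|_\cE\leq\theta^k|z|$, then
$$
\fint_\cE Q_{z'}(S)\,dx\geq2\theta^{2k}|z|^2.
$$
\end{lemma}

\begin{proof}
To get \eqref{H1}, use the Lipschitz constant $\theta^j\mu_j$ of $g_j$ for $j\leq k+1$ and the bound $\theta^jr_j$ for $j\geq k+2$.

Put $J=\lfloor k^{1/3}\rfloor$. For large $k$ we have $J\geq k_0$ and
\begin{equation}\label{J}
\sum_{j\leq J}\theta^j\mu_j\leq\theta^{k/2},\qquad r_J\leq2^{-\theta^J}\leq s_k^2.
\end{equation}
Suppose that $F\geq0$ has period $r_J$ in both variables and $\cE$ is any ellipse with semiaxes at least $s_k/2$. Counting the period squares that meet $\partial\cE$, we find
\begin{equation}\label{aver}
\fint_\cE F\,dx=(1+O(s_k))\int_{[0,1]^2}F\,dx.
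\end{equation}

Introduce
$$
\bar f=\sum_{J<j<k}f_j,\qquad L=\|\bar f\|_{L_2(0,1)},\qquad
S_0(x)=\sum_\xi(\xi\cdot z)\bar f(\xi\cdot x)\,\eta_\xi\nu_\xi^*.
$$
By orthogonality, $L\theta^{-k}\to(\theta^2-1)^{-1/2}=10^4$.

We first compare $\delta_zG$ with $S_0$. For $|h|\leq2|z|$, the function $\delta_hg-h\bar f$ consists of four groups of terms.

(a) The terms $\delta_hg_j$ with $j\leq J$. Their sum is bounded by $2\theta^{k/2}|z|$.

(b) The terms $\delta_hg_j-hf_j$ with $J<j<k$. Each is bounded by $4\theta^j\mu_j|z|$ and vanishes at distance more than $|h|$ from the jumps of $f_j$. There are at most three jumps per period. So the sum has $L_2(0,1)$ norm at most $N\Lambda_k|z|(r_k/r_{k-1})^{1/2}=o(|z|)$.

(c) The terms $\delta_hg_k$ and $\delta_hg_{k+1}$. Their sum has $L_2(0,1)$ norm at most $|h|(\theta^k+\theta^{k+1})\leq6\theta^k|z|$.

(d) The terms $\delta_hg_j$ with $j\geq k+2$. Their sum is bounded by $N\theta^kr_{k+2}=o(|z|)$.

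The functions in (b) and (c) have period $r_J$, so \eqref{aver} applies to them. Taking $h=\xi\cdot z$ and summing over $\xi$, we get $\|\delta_zG-S_0\|_\cE\leq25\theta^k|z|$ for large $k$. Hence
\begin{equation}\label{SS0}
\|S-S_0\|_\cE\leq26\theta^k|z|\leq L|z|/100.
\end{equation}

For different $\xi$ the functions $\bar f(\xi\cdot x)$ are orthogonal on $[0,1]^2$. Indeed, $\bar f$ has zero mean, and the variables $\xi\cdot x$ mod $1$ are pairwise independent and uniform. Therefore, with $e=z/|z|=(\cos\phi,\sin\phi)$,
\begin{align*}
\int_{[0,1]^2}|S_0|^2\,dx&=L^2\sum_\xi(\xi\cdot z)^2=3L^2|z|^2,\\
\int_{[0,1]^2}|S_0^*e|^2\,dx&=L^2\sum_\xi(\xi\cdot z)^2(\eta_\xi\cdot e)^2\\
&=L^2|z|^2\big(\tfrac12\sin^22\phi+\cos^22\phi\big)\leq L^2|z|^2.
\end{align*}
The vector $e'=z'/|z'|$ satisfies $|e'-e|\leq1/200$. By \eqref{aver}, \eqref{SS0}, and the triangle inequality, for large $k$,
$$
\|S\|_\cE\geq1.72\,L|z|,\qquad\|S^*e'\|_\cE\leq1.02\,L|z|.
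$$
It follows that $\fint_\cE Q_{z'}(S)\,dx\geq L^2|z|^2/3\geq2\theta^{2k}|z|^2$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s1}

Until the last paragraph of the proof, $d=2$. We take
$$
\mu_k=2^{k^2},\qquad n_k=\sum_{j=1}^k\lceil\theta^j\rceil\leq N\theta^k,\qquad\nu_\xi=\xi/|\xi|,
$$
so that \eqref{nk} holds, and define
$$
b_j(x)=-\frac12\sum_\xi|\xi|f_j(\xi\cdot x)\,\eta_\xi,\qquad b=\sum_{j\geq k_0}b_j.
$$
The number $k_0$ will be chosen large. In Steps 1--3 the constants $N$ do not depend on it.

\emph{Step 1, the Morrey norms.} By periodicity and \eqref{fk}, for $p\in[1,2]$,
\begin{equation}\label{bj}
\Big(\fint_{B_\rho(x)}|b_j|^p\,dy\Big)^{1/p}\leq N\theta^j\big(\mu_j^{1-2/p}+\mu_jI_{\rho\leq r_j}\big).
\end{equation}
Hence $\|b_j\|_{p,\beta}\leq N\theta^j(\mu_j^{1-2/p}+\mu_jr_j^\beta)$, which is summable for $p<2$ and $\beta>0$. So the series for $b$ converges absolutely almost everywhere (we set $b=0$ elsewhere), and \eqref{morrey} holds. The field $b$ has zero mean, and $\operatorname{div}b=0$ since $\eta_\xi\perp\xi$.

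\emph{Step 2, removing the drift.} Let $\Gamma$ be the Green's function of $-\Delta/2$ on $\bT^2=\bR^2/\mathbb Z^2$. Its first and second derivatives are bounded by $N|x|^{-1}$ and $N|x|^{-2}$, where $|x|$ is the distance to zero on the torus. For periodic $h$ set
$$
\cK h=D(\Gamma*h),\qquad m_h(\rho)=\sup_x\fint_{B_\rho(x)}|h|\,dy,\qquad[h]=\int_0^1m_h(\rho)\,d\rho.
$$
Splitting the convolution into dyadic annuli gives $\sup|\cK h|\leq N[h]$ and, for $|x-y|\leq t$,
\begin{equation}\label{K}
|\cK h(x)-\cK h(y)|\leq N\int_0^1m_h(\rho)\min(1,t/\rho)\,d\rho.
\end{equation}
In particular, $\cK h$ is continuous if $[h]<\infty$.

By \eqref{bj}, $[b]\to0$ as $k_0\to\infty$. So for large $k_0$ the map $u\mapsto\Gamma*((I+Du)b)$ is a contraction on the space of periodic $C^1$ vector fields with zero mean, normed by $\sup|Du|$. Let $u$ be its fixed point. The field $(I+Du)b$ has zero mean because $\operatorname{div}b=0$. Thus
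\begin{equation}\label{u}
\tfrac12\Delta u+(I+Du)b=0,\qquad\varepsilon:=\sup|Du|\leq N[b].
\end{equation}
We require $\varepsilon\leq1/400$. Then $\Phi(x)=x+u(x)$ is a $C^1$ diffeomorphism of $\bR^2$. Put
$$
\Psi=\Phi^{-1},\qquad\hat\sigma=(D\Phi)\circ\Psi.
$$
By Lemma \ref{ito}, $x_t$ solves \eqref{sde} if and only if $\hat x_t=\Phi(x_t)$ solves
\begin{equation}\label{hat}
d\hat x_t=\hat\sigma(\hat x_t)\,dw_t,\qquad\hat x_0=\Phi(x).
\end{equation}
We are going to check that $\hat\sigma$ satisfies the assumptions of Theorem \ref{crit}.

\emph{Step 3, the increments of $Du$.} Let $|h|\leq2|b_j|$, $|x-y|\leq t$, and $r_{k+2}\leq t\leq1$. Then $1+\ln(1/t)\leq N\theta^k$, and \eqref{bj}, \eqref{K} imply
$$
|\cK h(x)-\cK h(y)|\leq N\theta^j\min\big(\theta^k\mu_jt,\ \theta^k\mu_j^{-1}t+\mu_jr_j\big).
$$
The sum of the right-hand sides over $j\leq k+1$ is at most $N\theta^{2k}\mu_{k+1}t$. For large $k$ their sum over $j\geq k+2$ is at most
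\begin{equation}\label{tail}
N\theta^{2k}\mu_{k+2}^{-1}t+N\theta^k\mu_{k+2}r_{k+2}.
\end{equation}
Since $Du=\sum_j\cK((I+Du)b_j)$ and $Du$ is bounded, we obtain, for large $k$ and all $x,y$,
\begin{equation}\label{Du}
|Du(x)-Du(y)|\leq\tfrac12\Lambda_k(|x-y|+r_{k+2}).
\end{equation}

Next, $G$ minus its mean is the gradient of a periodic vector field whose Laplacian is $-2b$. Hence $\cK b$ differs from $G$ by a constant, and
$$
\delta_zDu-\delta_zG=\delta_z\cK((Du)b).
$$
Let $\cE$ and $z$ be as in Lemma \ref{field}, and let $B'\subset\bT^2$ be the disc of radius $10s_k$ concentric with $\cE$. Set $b'=\sum_{k_0\leq j\leq k+1}b_j$ and split $(Du)b$ into
$$
h_1=I_{B'}(Du)b',\qquad h_2=(1-I_{B'})(Du)b',\qquad h_3=(Du)(b-b').
$$
By \eqref{bj} and \eqref{J}, $\|b'\|_{B'}\leq N\theta^k$. By Parseval's identity, $\|D\cK h_1\|_{L_2(\bT^2)}\leq2\|h_1\|_{L_2(\bT^2)}$. Hence
$$
\|\delta_z\cK h_1\|_\cE\leq N\varepsilon\theta^k|z|.
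$$
Again by \eqref{bj} and \eqref{J}, $m_{b'}(\rho)\leq N\theta^{k/2}$ for $\rho\geq s_k$. The concentric disc of radius $3s_k$ contains $\cE$ and $\cE+z$, and in this disc
$$
|D\cK h_2|\leq N\int_{s_k}^1m_{b'}(\rho)\,\frac{d\rho}\rho\leq Nk^3\theta^{k/2}=o(\the^{k}).
$$
Finally, $|\delta_z\cK h_3|=o(|z|)$ by \eqref{tail} with $t=|z|$. We now fix $k_0$ so large that $N\varepsilon\leq1/2$ in the estimate for $h_1$. Then for all large $k$
\begin{equation}\label{close}
\|\delta_zDu-\delta_zG\|_\cE\leq\theta^k|z|.
\end{equation}

\emph{Step 4, conclusion.} The Lipschitz constant of $\Psi$ is less than $2$, so \eqref{Du} yields \eqref{H1} for $\hat\sigma$. It also shows that $D\Phi$ and $D\Psi$ are H\"older continuous of order $1/2$.

To check \eqref{H2}, take $B=B_{s_k}(y_0)$ and $r_{k+1}\leq|z|\leq r_k$. Put
$$
A=D\Psi(y_0),\qquad\zeta=Az,\qquad S=\delta_\zeta Du,\qquad\cE=\Psi(y_0)+AB_{s_k}.
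$$
Then $\cE$ is a $k$-ellipse, $|z-\zeta|\leq\varepsilon|\zeta|$, and $|S|\leq N\Lambda_k|z|$. For $y\in B$ we have $\Psi(y+z)=\Psi(y)+\zeta+O(s_k^{1/2}|z|)$, and by \eqref{Du}
$$
|\delta_z\hat\sigma(y)-S(\Psi(y))|\leq N\Lambda_ks_k^{1/2}|z|.
$$
Moreover, $\Psi(B)$ lies between the dilations of $\cE$ about its center by the factors $1\pm Ns_k^{1/2}$, and $\det D\Psi=(1+O(s_k^{1/2}))\det A$ on $B$. Changing variables, we get
$$
\fint_BQ_z(\delta_z\hat\sigma)\,dy\geq\fint_\cE Q_z(S)\,dx-N\Lambda_k^2s_k^{1/2}|z|^2.
$$
Owing to \eqref{close}, Lemma \ref{field} applies with $(\zeta,z)$ in place of $(z,z')$. So the last average is at least $2\theta^{2k}|\zeta|^2$, and \eqref{H2} follows for large $k$.

By Theorem \ref{crit} and Remark \ref{dim}, equation \eqref{hat} is weakly well posed, branches everywhere, and has no strong solutions. The diffeomorphism $\Psi$ carries these properties over to \eqref{sde}. For $d>2$ take the drift $(b(x^1,x^2),0,\dots,0)$, which still satisfies \eqref{morrey}, apply $\Phi$ to the first two coordinates, and use Remark \ref{dim} again. \qed

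\begin{remark}
Keep $\mu_k,n_k$ as in this section, but take $\nu_\xi=\eta_\xi$, zero drift, and $\sigma=I+G$. This symmetric matrix satisfies the assumptions of Theorem \ref{crit} by Lemma \ref{field}. The computation in Step 1 gives $\|D\sigma\|_{p,\beta}<\infty$ for all $p\in[1,2)$, $\beta>0$. Hence the Morrey exponent of $D\sigma$ in theorems like those of \cite{Kr23}, \cite{Kr26} cannot be taken below $2$ either.
\end{remark}

\section{Proof of Theorem \ref{thm2}}\label{s2}

(i) We include the short argument for completeness. The function $2\int_0^1\omega(ra)\,da$ is concave, nondecreasing, of class $C^1$ for $r>0$, and lies between $\omega$ and $2\omega$. So we may assume that $\omega\in C^1(0,\infty)$. For $\varepsilon>0$ put
$$
\phi_\varepsilon(z)=\int_0^{|z|}\frac{r\,dr}{\omega^2(r)+\varepsilon}.
$$
Since $0\leq r\omega'\leq\omega$, we have $\phi_\varepsilon\in C^2(\bR^d)$ and $D^2\phi_\varepsilon(z)\leq(\omega^2(|z|)+\varepsilon)^{-1}I$. For any pair with $z_0=0$, It\^o's formula gives $E\phi_\varepsilon(z_t)\leq t/2$. By \eqref{WY}, $\phi_\varepsilon(z)\uparrow\infty$ as $\varepsilon\downarrow0$ if $z\neq0$, and so $z_t=0$ (a.s.). Solutions exist because $\sigma$ is bounded and continuous, and they are strong by the Yamada--Watanabe theorem \cite{YW}.

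(ii) By concavity, $\ell_n=2^n\omega(2^{-n})$, $n\geq0$, is a nondecreasing sequence. The failure of \eqref{WY} implies that $\sum\ell_n^{-2}<\infty$. Let $m_k$ be the least $n$ with $\ell_n\geq\theta^k$, which is also the number of those $n$ for which $\ell_n<\theta^k$. Then
$$
\sum_km_k\theta^{-2k}=\sum_n\ \sum_{k:\,\theta^k>\ell_n}\theta^{-2k}\leq N\sum_n\ell_n^{-2}<\infty.
$$
Consequently, $n_k=m_k+\sum_{j=1}^k\lceil\theta^j\rceil$, $k\geq1$, satisfy \eqref{nk}.

Define $G$ by \eqref{G} with $\mu_k=1$ and $\nu_\xi=\eta_\xi$, and let $\sigma=I+G$. For large $k_0$ this matrix is $\bS_\delta$-valued and $|\sigma-I|\leq1/2$. By Lemma \ref{field} with $S=\delta_zG$ and $z'=z$, it satisfies the assumptions of Theorem \ref{crit}.

If $t=|x-y|\in[r_{k+1},r_k]$ with $k\geq1$, then $\omega(t)/t\geq\ell_{m_k}\geq\theta^k$, and
$$
|G(x)-G(y)|\leq N\sum_{j\geq1}\theta^j\min(t,r_j)\leq N\theta^kt\leq N_0\,\omega(t)
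$$
with an absolute constant $N_0$. For $t\geq r_1$ the sum is the same as for $t=r_1$, so the bound $N_0\omega(t)$ holds for all $t$. Performing the construction for $\omega/N_0$ in place of $\omega$, we get \eqref{mod}. Remark \ref{dim} now gives the result for every $d\geq2$. \qed

\section{Proof of Theorem \ref{thm3}}\label{s3}

Since $\sigma$ is a scalar, solutions of \eqref{sde} are obtained from a Wiener process $\tilde w_t$ starting at $x$ by the time change inverse to $\int_0^t\sigma^{-2}(\tilde w_s)\,ds$, and every solution has this form. So the equation is weakly well posed, and Lemma \ref{pairs} applies.

Let $\psi_0$ be a local defining function of $\partial\cO$ at the given boundary point. Choose its sign so that its Hessian is positive definite on the tangent plane. For large $\lambda$ the function $e^{\lambda\psi_0}-1$ has positive definite Hessian at that point. Thus there are a small open ball $U$ centered there and a bounded $\psi\in C^3(\bR^d)$ such that, in $U$, $\psi$ vanishes exactly on $\partial\cO$ and
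$$
|D\psi|\geq c,\qquad D^2\psi\geq cI.
$$
By shrinking $U$ we also arrange that, for $x,y\in U$,
\begin{equation}\label{AB}
\begin{aligned}
|\sigma(y)D\psi(y)+\sigma(x)D\psi(x)|&\geq c,\\
|\sigma(y)D\psi(y)-\sigma(x)D\psi(x)|&\geq c\quad\text{if }\sigma(x)\ne\sigma(y).
\end{aligned}
\end{equation}

The following lemma limits the local time on $\partial\cO$ that $x_t$ can gain while $|z_t|$ stays of one order of magnitude.

\begin{lemma}\label{loc}
There is a constant $N$ such that the following holds for all sufficiently small $r>0$ and every pair. Let $\tau\leq\tau'$ be bounded stopping times such that, on $\{\tau<\tau'\}$, we have $x_t,y_t\in U$ and $r/2\leq|z_t|\leq2r$ for all $t\in[\tau,\tau']$. Then
$$
E\big(|\psi(x_{\tau'})|-|\psi(x_\tau)|\big)\leq N\sqrt r\,P(\tau<\tau')+NE(\tau'-\tau).
$$
\end{lemma}

\begin{proof}
We drop the subscript $t$ and put
$$
p=\psi(y)+\psi(x),\quad q=\psi(y)-\psi(x),\quad v=q/r,\quad\rho=(p^2+v^2)^{1/2}\leq N.
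$$
The martingale parts of $dp$ and $dv$ are $A\cdot dw$ and $B\cdot dw$, where
$$
A=\sigma(y)D\psi(y)+\sigma(x)D\psi(x),\qquad rB=\sigma(y)D\psi(y)-\sigma(x)D\psi(x).
$$
Fix a function $h(p,q)$ that is smooth outside the origin, positively homogeneous of degree one, and equal to $|p|$ for $|p|\geq|q|/2$. Define
$$
\varepsilon=\sqrt r,\qquad W=h(p,q)\rho^\varepsilon-M\varepsilon\rho^{1+\varepsilon}.
$$
Here $M\geq1$ will be chosen independently of $r$, and $r$ is so small that $M\varepsilon\leq1$. We have $|h|\leq N\rho$, $\rho|\rho^\varepsilon-1|\leq N\varepsilon$, and $|h-2|\psi(x)||\leq N|q|$. Hence
\begin{equation}\label{W}
\big|W-2|\psi(x)|\big|\leq NM\sqrt r.
\end{equation}

We claim that, wherever $\rho>0$, the drift of $W$ computed by It\^o's formula is bounded above by a constant independent of $r$. We shall use that the Hessian of $\rho^{1+\varepsilon}$ in the variables $(p,v)$ has the eigenvalues
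\begin{equation}\label{eig}
(1+\varepsilon)\rho^{\varepsilon-1}\quad\text{and}\quad\varepsilon(1+\varepsilon)\rho^{\varepsilon-1}.
\end{equation}

\emph{Case 1, $\sigma(x)=\sigma(y)$.} Then $|p|\geq|q|$, and $W=|p|\rho^\varepsilon-M\varepsilon\rho^{1+\varepsilon}$ near the point in question, at which $p\ne0$. The vectors $A,B$, the drifts of $p,v$, and the gradient of $W$ in $(p,v)$ are bounded by $N$. So the first order terms are bounded. The Hessian of $|p|\rho^\varepsilon$ in $(p,v)$ is bounded by $N\varepsilon\rho^{\varepsilon-1}$.

With $e=z/|z|$, the uniform convexity of $\psi$ and Taylor's formula give
$$
B\cdot e\geq c,\qquad|A\cdot e|\leq N(|v|+r).
$$
Also $|A|\geq c$. It follows that, for a constant $v_0>0$ and small $r$, the Gram matrix of $A,B$ is at least $cI$ whenever $|v|\leq v_0$. By \eqref{eig}, the second order terms do not exceed
$$
(N-cMI_{|v|\leq v_0})\,\varepsilon\rho^{\varepsilon-1}.
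$$
For large $M$ this is negative if $|v|\leq v_0$. Otherwise it is bounded, since $\rho\geq v_0$.

\emph{Case 2, $\sigma(x)\ne\sigma(y)$.} Then $|p|\leq|q|$, so that $|q|\leq r\rho\leq2|q|$. The drifts and diffusion vectors of $p,q$ are bounded. The derivatives of order $i\leq2$ of $h\rho^\varepsilon$ in the variables $(p,q)$ are bounded by $N\rho^\varepsilon|q|^{1-i}$. Hence the drift of $h\rho^\varepsilon$ is at most $N\rho^{\varepsilon-1}/r$.

By \eqref{AB} we have $|B|\geq c/r$. So, by \eqref{eig}, the drift of $\rho^{1+\varepsilon}$ is at least $c\varepsilon\rho^{\varepsilon-1}r^{-2}-N\rho^\varepsilon/r$. Since $\varepsilon^2=r$ and $M\varepsilon\leq1$, the drift of $W$ is at most $(N-cM)\rho^{\varepsilon-1}/r$, which is negative for large $M$. This proves the claim.

It remains to deal with the point $\rho=0$. For $\kappa>0$ replace $W$ with $W\phi(\rho/\kappa)$, where $\phi$ is smooth, vanishes near zero, and equals one on $[1,\infty)$. Since $W$ is homogeneous of degree $1+\varepsilon$, the drift of the new function on $\{\rho\leq\kappa\}$ is bounded by $N(r)\kappa^{\varepsilon-1}$. The process $p$ has bounded coefficients and $|A|\geq c$. By Tanaka's formula and the occupation formula, the expected time in $[\tau,\tau']$ at which $|p|\leq\kappa$ is $O(\kappa)$. We apply It\^o's formula and let $\kappa\downarrow0$ to obtain
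$$
EI_{\tau<\tau'}(W_{\tau'}-W_\tau)\leq NE(\tau'-\tau).
$$
Together with \eqref{W} this gives the assertion.
\end{proof}

Now suppose that there is a strong solution on $[0,T]$ starting from $x$. Take pairs starting from $(x,y_n)$ with $|y_n-x|=2^{-n}$.

Let $U'$ and $U''$ be the balls concentric with $U$ whose radii are one half and one quarter of its radius. Let $F$ be the event that $x_t$ hits $\partial\cO\cap\bar U''$ by time $T/2$. The support theorem for the Wiener process and the time change show that $P(F)>0$. Fix $a\in(0,T/2)$. On $F$, let $\tau$ be the above hitting time, and let $\tau'$ be the minimum of $\tau+a$ and the first exit time of $x_t$ from $U'$ after $\tau$. Outside $F$ put $\tau=\tau'=T$. The joint law of $x_\cdot,\tau,\tau'$ does not depend on $n$.

The coefficient in $dz_t=(\sigma(y_t)-\sigma(x_t))\,dw_t$ is a scalar. Hence $z_t$ is a continuous time change of a $d$-dimensional Wiener process starting from $z_0\neq0$, and it never vanishes. Let $\tau_0=0$ and let $\tau_{i+1}\leq\infty$ be the first time after $\tau_i$ at which $|z_t|$ equals $2|z_{\tau_i}|$ or $|z_{\tau_i}|/2$. Then $\tau_i\to\infty$. Fix a large $J$, take $n>J$, and let $\gamma$ be the first time at which $|z_t|=2^{-J}$.

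The numbers $-\log_2|z_{\tau_i}|$ with $\tau_i<\infty$ form an initial segment of a nearest neighbor random walk that steps down with probability at least $1/2$. From a level $j>J$ this walk reaches $J$ before returning to $j$ with probability at least $1/(2(j-J))$. Therefore
$$
\sum_iP(\tau_i<\gamma,\ |z_{\tau_i}|=2^{-j})\leq2(j-J).
$$

Put $\lambda_i=(\tau_i\vee\tau)\wedge\tau'\wedge\gamma$. If $\lambda_i<\lambda_{i+1}$, then $\tau_i<\gamma$ and
$$
[\lambda_i,\lambda_{i+1}]\subset[\tau_i,\tau_{i+1}]\cap[\tau,\tau'].
$$
On this interval $x_t,y_t\in U$, provided $J$ is large. Apply Lemma \ref{loc} with $r=2^{-j}$ to $\lambda_i,\lambda_{i+1}$ on the $\cF_{\lambda_i}$-measurable event $\{\tau_i\leq\lambda_i,\ |z_{\tau_i}|=2^{-j}\}$. Summation over $i$ and $j>J$ yields
$$
E\big(|\psi(x_{\tau'\wedge\gamma})|-|\psi(x_{\tau\wedge\gamma})|\big)\leq N2^{-J/2}+Na.
$$
Since $\psi(x_\tau)=0$ on $F$, the left-hand side is at least $EI_FI_{\gamma>T}|\psi(x_{\tau'})|$. By Lemma \ref{pairs}\,(iii), $P(\gamma>T)\to1$ as $n\to\infty$. Letting $n\to\infty$ and then $J\to\infty$, we arrive at
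\begin{equation}\label{contr}
EI_F|\psi(x_{\tau'})|\leq Na.
\end{equation}

On the other hand, on $F$ we have $\psi(x_{\tau'})=m+O(a)$, where
$$
m=\int_\tau^{\tau'}\sigma(x_t)D\psi(x_t)\cdot dw_t.
$$
For small $a$, on $F$, we have $P(\tau'=\tau+a\mid\cF_\tau)\geq1/2$. So $E(m^2\mid\cF_\tau)\geq ca$, while $E(m^4\mid\cF_\tau)\leq Na^2$. H\"older's inequality gives $E(|m|\mid\cF_\tau)\geq c\sqrt a$ on $F$. This contradicts \eqref{contr} as $a\downarrow0$. \qed

\section{Appendix: a version of It\^o's formula}\label{app}

We use the notation of Section \ref{s1}, with $d=2$. The H\"older continuity of $\hat\sigma$ was obtained there without using the lemma below, so \eqref{param} is available for \eqref{hat}. The change of variables is that of \cite{Zv}. We need it for all solutions, with no a priori assumption on their occupation measures.

\begin{lemma}\label{ito}
A process $x_t$ solves \eqref{sde} with $\sigma=I$ if and only if $\hat x_t=\Phi(x_t)$ solves \eqref{hat} with the same Wiener process.
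\end{lemma}

\begin{proof}
Let $x_t$ solve \eqref{sde}. Fix $T>0$ and let $\gamma\leq T$ be a stopping time with $\int_0^\gamma|b(x_s)|\,ds\leq T$. For a smooth periodic $h\geq0$ with mean $\bar h$, the function $v=\Gamma*h$ satisfies $\Delta v/2=\bar h-h$. The quantities $\bar h$, $\sup|Dv|$, and the oscillation of $v$ are at most $N[h]$. It\^o's formula for $v(x_t)$ therefore yields
\begin{equation}\label{occ}
E\int_0^\gamma h(x_s)\,ds\leq N(1+T)[h].
\end{equation}
Since $[h]\leq N\|h\|_{L_3(\bT^2)}$, the occupation measure is absolutely continuous. Mollification does not increase $[h]$, so by Fatou's lemma \eqref{occ} holds for all Borel periodic $h\geq0$.

For $h=\Delta u$ we have $[h]<\infty$ by \eqref{u}. Its mollifications $h^{(\kappa)}$ satisfy $[h^{(\kappa)}-h]\to0$ by dominated convergence. Also $Du^{(\kappa)}\to Du$ uniformly. Hence we can pass to the limit in It\^o's formula for $u^{(\kappa)}(x_{t\wedge\gamma})$. Using \eqref{u} and letting $T,\gamma\to\infty$, we get $d\Phi(x_t)=D\Phi(x_t)\,dw_t$, which is \eqref{hat}.

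Conversely, let $\hat x_t$ solve \eqref{hat} and set $x_t=\Psi(\hat x_t)$. By the Calder\'on--Zygmund estimate, $u\in W^2_{3/2}(\bT^2)$. Since $D\Psi=(D\Phi)^{-1}\circ\Psi$, the periodic function $\Psi(y)-y$ belongs to the same space. Applying $\Delta/2+b\cdot D$ to the identity $\Psi(\Phi(x))=x$ and using \eqref{u}, we find
$$
\tfrac12(\hat\sigma\hat\sigma^*)^{ij}D_{ij}\Psi=b\circ\Psi\quad\text{(a.e.)}.
$$
Also $(D\Psi)\hat\sigma=I$. For $t\geq t_0>0$ the law of $\hat x_t$ mod $\mathbb Z^2$ has a uniformly bounded density. So It\^o's formula for the mollifications of $\Psi$ passes to the limit and gives
$$
x_t-x_{t_0}=w_t-w_{t_0}+\int_{t_0}^tb(x_s)\,ds.
$$
Finally, the Gaussian bound contained in \eqref{param} and the inequality $\|b\|_{1,1/2}<\infty$ imply that $E|b(x_s)|\leq Ns^{-1/4}$ for $s\leq1$. This allows us to let $t_0\downarrow0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M.T. Barlow, \emph{One-dimensional stochastic differential equations with no strong solution}, J. London Math. Soc. (2), Vol. 26 (1982), 335--347.

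\bibitem{BC} R.F. Bass and Z.-Q. Chen, \emph{Brownian motion with singular drift}, Ann. Probab., Vol. 31 (2003), 791--817.

\bibitem{BFGM} L. Beck, F. Flandoli, M. Gubinelli, and M. Maurelli, \emph{Stochastic ODEs and stochastic linear PDEs with critical drift: regularity, duality and uniqueness}, Electron. J. Probab., Vol. 24 (2019), No. 136.

\bibitem{Ch} A.S. Cherny, \emph{On the uniqueness in law and the pathwise uniqueness for stochastic differential equations}, Theory Probab. Appl., Vol. 46 (2002), 406--419.

\bibitem{Fr} A. Friedman, ``Partial differential equations of parabolic type'', Prentice-Hall, 1964.

\bibitem{HR} E. Hess-Childs and K. Rowan, \emph{Sharp pathwise nonuniqueness for additive SDEs}, arXiv:2604.23883.

\bibitem{KS} I. Karatzas and S.E. Shreve, ``Brownian motion and stochastic calculus'', 2nd ed., Springer, 1991.

\bibitem{Ki} D. Kinzebulatov, \emph{Parabolic equations and SDEs with time-inhomogeneous Morrey drift}, NoDEA Nonlinear Differential Equations Appl. (2025).

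\bibitem{KM} D. Kinzebulatov and K.R. Madou, \emph{Strong solutions of SDEs with singular (form-bounded) drift via R\"ockner--Zhao approach}, Stoch. Dyn. (2025).

\bibitem{Kr77} N.V. Krylov, ``Controlled diffusion processes'', Springer, 1980.

\bibitem{Kr21} N.V. Krylov, \emph{On diffusion processes with drift in a Morrey class containing $L_{d+2}$}, arXiv preprint, April 2021.

\bibitem{Kr23} N.V. Krylov, \emph{On strong solutions of It\^o's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$}, Ann. Probab., Vol. 51 (2023), 1729--1751.

\bibitem{Kr26} N.V. Krylov, ``Stochastic It\^o equations and parabolic second-order equations with singular drift'', arXiv:2605.03236.

\bibitem{KR} N.V. Krylov and M. R\"ockner, \emph{Strong solutions of stochastic equations with singular time dependent drift}, Probab. Theory Related Fields, Vol. 131 (2005), 154--196.

\bibitem{LR} Y. Le Jan and O. Raimond, \emph{Integration of Brownian vector fields}, Ann. Probab., Vol. 30 (2002), 826--873.

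\bibitem{LZ} D. Luo and G. Zhao, \emph{Strong solvability and its failure for critical SDEs}, arXiv:2610.41128.

\bibitem{Na} S. Nakao, \emph{On the pathwise uniqueness of solutions of one-dimensional stochastic differential equations}, Osaka J. Math., Vol. 9 (1972), 513--518.

\bibitem{RZ1} M. R\"ockner and G. Zhao, \emph{SDEs with critical time dependent drifts: weak solutions}, arXiv:2012.04161.

\bibitem{RZ2} M. R\"ockner and G. Zhao, \emph{SDEs with critical time dependent drifts: strong solutions}, arXiv:2103.05803.

\bibitem{SV} D.W. Stroock and S.R.S. Varadhan, ``Multidimensional diffusion processes'', Springer, 1979.

\bibitem{Ts} B.S. Tsirelson, \emph{An example of a stochastic differential equation having no strong solution}, Theory Probab. Appl., Vol. 20 (1975), 416--418.

\bibitem{Ve} A.Yu. Veretennikov, \emph{On strong solutions and explicit formulas for solutions of stochastic integral equations}, Math. USSR Sbornik, Vol. 39 (1981), 387--403.

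\bibitem{WY} S. Watanabe and T. Yamada, \emph{On the uniqueness of solutions of stochastic differential equations II}, J. Math. Kyoto Univ., Vol. 11 (1971), 553--563.

\bibitem{YW} T. Yamada and S. Watanabe, \emph{On the uniqueness of solutions of stochastic differential equations}, J. Math. Kyoto Univ., Vol. 11 (1971), 155--167.

\bibitem{Zv} A.K. Zvonkin, \emph{A transformation of the phase space of a diffusion process that removes the drift}, Math. USSR Sbornik, Vol. 22 (1974), 129--149.

\end{thebibliography}

\medskip
\noindent\emph{Correction.} In Step 3 of Section \ref{s1}, the last term of the display estimating $|D\cK h_2|$ should read $o(\theta^{k})$.

\end{document}
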